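\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
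\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fP}{\mathfrak P}
\newcommand{\be}{\mathbf e}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Arithmetic transfer for inner forms of $GL_{2n}$ over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arithmetic transfer conjecture of Li and Mihatsch over all local fields of positive characteristic, for central simple algebras of every degree $2n$ and every Hasse invariant. We also prove its extension to higher derivatives. The main ingredient is a support theorem for parabolic Hitchin fibrations of the pair $(GL_{2n},GL_n\times GL_n)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
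A unitary Shimura variety attached to a central simple algebra (CSA) of degree $2n$ carries cycles in the arithmetic middle dimension that are defined by quadratic multiplication. Their heights should satisfy a formula of Gross--Zagier type. In the relative trace formula approach to such a formula, the places where the algebra ramifies are governed by a local identity, the arithmetic transfer (AT) conjecture of Li and Mihatsch \cite{LM}.

The cases of this conjecture in the literature concern $n\le2$, or isogeny classes that reduce to $n\le 2$. The split algebra is treated in \cite{Li1,Li2,LM0}, Hasse invariant $1/2$ is reduced to the split case in \cite{HM}, and division algebras of degree $4$ are treated in \cite{LM}. These results rest on explicit evaluations of both sides. For a general Hasse invariant, no explicit description of the moduli spaces is known, several isogeny classes contribute, and the intersections can have large dimension.

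The conjecture is formulated over any non-archimedean local field. In this paper we prove it in positive characteristic.

\subsection{The Arithmetic Transfer Conjecture}
Let $F=\F_q(\!(\pi)\!)$, let $E/F$ be the unramified quadratic extension, and let $\eta$ be its character. Put $G'=GL_{2n}(F)$ and $H'=GL_n(F)\times GL_n(F)$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with invertible blocks, let $\delta_\gamma$ be the characteristic polynomial of $a^{-1}bd^{-1}c$, and put
$$\Omega(\gamma,s)=\eta(\det cd^{-1})\,|\det b^{-1}c|^s.$$
The element $\gamma$ is regular semi-simple if its \emph{invariant} $\delta_\gamma$ is separable. For such $\gamma$ and for $f'\in C_c^\infty(G')$, set
$$\Orb(\gamma,f',s)=\int_{(H'\times H')_\gamma\backslash H'\times H'} f'(h_1^{-1}\gamma h_2)\,\Omega(h_1^{-1}\gamma h_2,s)\,dh_1dh_2.$$
Maximal compact subgroups have volume $1$. We write $\Orb(\gamma,f')$ and $\partial\!\Orb(\gamma,f')$ for the value and the derivative at $s=0$.

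Let $D\supset E$ be a CSA of degree $2n$ and index $\ell$ over $F$, and let $C$ be the centralizer of $E$. Let $O_D$ be a maximal order such that $O_C=C\cap O_D$ is maximal. Put $G=D^{\mathrm{op},\times}$, $H=C^{\mathrm{op},\times}$ and $f_D=1_{O_D^\times}$. Write $g=g_++g_-$ for the decomposition of $g\in G$ into its $E$-linear and conjugate linear parts, and put $z_g=g_+^{-1}g_-$. The invariant of $g$ is the square root of the reduced characteristic polynomial of $z_g^2$. Two elements \emph{match} if their invariants agree. A function $f'$ is a \emph{transfer} of $f_D$ if $\Orb(\gamma,f')$ equals the $(H\times H)$-orbital integral $\Orb(g,f_D)$ whenever $g$ matches $\gamma$, and vanishes if there is no such $g$.

Each isogeny class $b\in B(H,\mu_H)$ of special $O_C$-modules defines Rapoport--Zink spaces $\cM_C\subset\cM_D$ of dimensions $n$ and $2n$, with actions of groups $H_b\subset G_b$. For regular semi-simple $g\in G_b$, let $\Int(g)$ be the intersection number of $\cM_C$ and $g\cM_C$ modulo a lattice of covolume $1$ in their common stabilizer \cite[Definition 4.21]{LM}. These definitions are recalled in \S\ref{s:int}.

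\begin{conj}[{\cite[Conjecture 4.24]{LM}}]\label{conj}
There is a transfer $f'$ of $f_D$ such that, for all regular semi-simple $\gamma\in G'$,
$$\partial\!\Orb(\gamma,f')=\begin{cases}2\Int(g)\log(q)&\text{if $\gamma$ matches $g\in G_b$ for some $b\in B(H,\mu_H)$,}\\0&\text{otherwise.}\end{cases}$$
\end{conj}

\subsection{Main Results}

\begin{thm}\label{thm:A}
Conjecture \ref{conj} holds for all $q$, all $n$ and all $D$.
\end{thm}

Li and Mihatsch speculate that the correction terms in their conjecture come from parahoric subgroups. For even index, our proof yields a statement of this kind. Given a partition $\mu=(\mu_0,\mu_1,\ldots)$ of $n$, let $\fA_\mu\subset M_n(O_F)$ be the standard hereditary order with block sizes $\mu$ and let $\fP_\mu$ be its radical. Then
$$\mathrm{Par}_\mu=\begin{pmatrix}\fA_\mu^\times&\fP_\mu\\ \fA_\mu&\fA_\mu^\times\end{pmatrix}$$
is a parahoric subgroup of $G'$ with block sizes $(\mu_0,\mu_0,\mu_1,\mu_1,\ldots)$.

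\begin{thm}\label{thm:B}
If $\ell$ is even, then $f'$ can be chosen as a $\Q$-linear combination of left $H'$-translates of the functions $1_{\mathrm{Par}_\mu}$, where $\mu$ has at most $\ell/2$ parts.
\end{thm}

For a division algebra of degree $4$, these are the Iwahori and the parahoric function of \cite[Theorem 1.6]{LM}.

The spaces $\cM_C$ and $\cM_D$ have analogs with any number $k\geq 0$ of legs. In \S\ref{s:int} we define their total intersection number $\Int_k(\delta)$ for a given invariant $\delta$.

\begin{thm}\label{thm:C}
For every $D$ and every $k_0\geq 0$, there is a transfer $f'$ of $f_D$ such that, for all regular semi-simple $\gamma$ and all $k\le k_0$,
$$\frac{d^k}{ds^k}\Big|_{s=0}\Orb(\gamma,f',s)=\Int_k(\delta_\gamma)\log(q)^k .$$
\end{thm}

These results have two limitations. First, nothing is proved here for $p$-adic fields. Second, our test functions are found by solving a finite triangular system of linear equations. We do not claim that the particular function $f'_D$ of \cite[Conjectures 1.1 and 1.5]{LM} is a transfer of $f_D$.

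\subsection{Key Aspects}
(1) Following Yun--Zhang \cite{YZ}, we write the intersection numbers as traces of Frobenius and Hecke operators on the cohomology of Hitchin fibers. This strategy for local problems is described in Yun's survey \cite{Yun2}. Related fibrations are used for a relative fundamental lemma by Hameister--Leslie \cite{HL}. In our situation, the leg runs into the point that carries the parabolic structure, and the Frobenius is twisted by a rotation of that structure.

(2) We never compute these operators. Instead, we show that there are so few perverse sheaves on which they can act that their traces have to be orbital integrals. More precisely, Theorem \ref{thm:support} states that every support of our Hitchin fibrations is the closure of a Newton stratum \emph{with slopes in $\{0,1,1/2,\ldots,1/n\}$}. It also restricts the monodromy along these strata. The positive slopes are those of the Kazhdan--Lusztig map \cite{KL} for $GL_n$. Each of the strata is the generic stratum for explicit test functions, which leads to the triangular system.

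(3) The support theorem is proved in two steps. Deligne--Lusztig reduction, in the form due to He--Nie \cite{HN,He}, together with a version of Ng\^o's support inequality \cite{Ngo}, shows that the supports are Newton strata. (For the usual parabolic Hitchin fibration, Ng\^o's method was used by Yun \cite{Yun1}.) Singular supports then single out the above slopes. The use of singular supports to bound supports is an idea of Migliorini--Shende \cite{MS}.

\subsection{Open Directions}
The main open problem is the $p$-adic case. It would also be interesting to have closed formulas for the coefficients in Theorem \ref{thm:B}.

\subsection{Layout of the paper}
Part 1 is local. It reduces the three theorems to a trace formula (Proposition \ref{prop:trace}) and an identity of traces (Theorem \ref{thm:lie}). Part 2 is global. The trace formula is proved in \S\ref{s:hitchin}, the support theorem in \S\ref{s:newton} and \S\ref{s:support}, and the identity of traces in \S\ref{s:end}.

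\part{Reduction to lattice chains}

\section{Lattice Chains}

\subsection{Setting}
Let $\F$ be an algebraic closure of $\F_q$ with Frobenius $\sigma$. Put $O=\F[\![\pi]\!]$ and $\breve F=\F(\!(\pi)\!)$. The symbol $\F'$ always denotes a finite extension of $\F_q$. Cohomology is taken with compact supports and coefficients in $\Ql$, where $l\nmid q$. Let $d$ be the index of $C$ and put $m=n/d$. We set $\ep=0$ if $\ell$ is odd, in which case $d=\ell$, and $\ep=1$ if $\ell$ is even, in which case $d=\ell/2$.

We call $\delta\in O[T]$ \emph{admissible} if it is monic of degree $n$, separable over $\breve F$, and $\delta(0)\ne0$. We then write
$$L=\breve F[T]/(\delta),\qquad w=T\bmod\delta,\qquad r=v(\delta(0)).$$
Let $\Gamma\subset L^\times$ be generated by uniformizers of the field factors of $L$. If $\delta$ is defined over $\F'$, we choose them so that they are permuted by the Frobenius of $\F'$.

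A \emph{type} $t=(\mu,B)$ consists of a composition $\mu=(\mu_0,\ldots,\mu_{h-1})$ of $n$ and a subset $B\subseteq\Z/h$. Put $i'=i$ if $i\in B$ and $i'=i+1$ otherwise. A \emph{chain} with steps $\mu$ is a sequence of lattices $\La_i\supset\La_{i+1}$, $i\in\Z$, such that $\La_{i+h}=\pi\La_i$ and $\La_i/\La_{i+1}$ has rank $\mu_i$. It is \emph{full} if all steps are $1$.

\begin{defn}
For an $\F$-algebra $R$, let $X^t_\delta(R)$ be the set of pairs $(\La^+_\bullet,\La^-_\bullet)$ of chains of $R[\![\pi]\!]$-lattices in $L\widehat\otimes R$ with steps $\mu$ such that
\begin{equation}\label{eq:chain}
\La_i^+\subseteq\La_i^-\quad\text{and}\quad w\La_i^-\subseteq\La^+_{i'}\qquad\text{for all }i.
\end{equation}
Let $X^t_{\delta,c}$ be the open and closed subspace where $\La_0^-/\La_0^+$ has rank $c$.
\end{defn}

All these lattices are $O[w]$-stable. As for affine Springer fibers, it follows that the reduced subspace of $X^t_\delta/\Gamma$ is proper.

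\subsection{Orbital integrals}
For $\delta$ defined over $\F'$ and a variable $u$, put
$$O_t(\delta,u)=\sum_c(-1)^c\exp((r-2c)u)\cdot\#(X^t_{\delta,c}/\Gamma)(\F').$$
Let $\fP_t\subseteq\fA_\mu$ be the ideal of elements that map the $i$-th standard lattice into the $i'$-th one for all $i$. Consider the order $\left(\begin{smallmatrix}\fA_\mu&\fP_t\\ \fA_\mu&\fA_\mu\end{smallmatrix}\right)$. Let $\phi_t\in C_c^\infty(G')$ be $\mathrm{vol}(\fA_\mu^\times\times\fA_\mu^\times)^{-2}$ times the indicator function of the set of those units of this order whose diagonal blocks lie in $\fA_\mu^\times$. If $B=\emptyset$, this set is $\mathrm{Par}_\mu$.

We call an invariant $\delta$ \emph{integral} if $\delta\in O_F[T]$ and $\delta(1)\in O_F^\times$.

\begin{lem}\label{lem:orb}
We have $\Orb(\gamma,\phi_t,s)=O_t(\delta_\gamma,s\log q)$ if $\delta_\gamma$ is integral, and $\Orb(\gamma,\phi_t,s)=0$ otherwise.
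\end{lem}
\begin{proof}
We may take $\gamma=1+z$ with $z=\left(\begin{smallmatrix}0&w\\1&0\end{smallmatrix}\right)$. Then $h_1^{-1}\gamma h_2$ lies in the support of $\phi_t$ if and only if $h_1\in h_2(\fA_\mu^\times\times\fA_\mu^\times)$, the element $h_2^{-1}zh_2$ lies in the order, and $\det\gamma=\delta(1)$ is a unit. The second condition says that the two chains defined by $h_2$ satisfy \eqref{eq:chain}. The transfer factor is then $(-1)^cq^{(r-2c)s}$.

It remains to see that $(X^t_\delta/\Gamma)(\F_q)=X^t_\delta(\F_q)/\Gamma^\sigma$. If $\gamma_0\in\Gamma$ and $\gamma_0\sigma$ fixes a lattice, then the image of $\gamma_0$ in the coinvariants $\Gamma_\sigma$ is torsion. It is then trivial, because $\Gamma$ is a permutation module.
\end{proof}

\subsection{Hecke operators}
Let $t_D$ be the type with $\mu=(m,\ldots,m)$ and $i'=i+\ep$. We abbreviate $X_\delta=X_\delta^{t_D}$.

Let $\La_\bullet$ be a chain over $R$ and let $\zeta\in R$ be nilpotent. A \emph{modification} of sign $+$ (resp.\ $-$) with leg $\zeta$ is a chain $\La'_\bullet\supset\La_\bullet$ (resp.\ $\La'_\bullet\subset\La_\bullet$) such that all quotients $Q_i$ are invertible $R$-modules on which $\pi$ acts as $\zeta$. The pairs $(\zeta,\La'_\bullet)$ form the total space of a Drinfeld local model, with local equations $t_1\cdots t_e=\zeta$. It is formally smooth over $R$, of relative dimension equal to the rank of the lattices.

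Let $\cH^\pm$ parametrize pairs of points $(\La^+,\La^-)$ and $(\La'^+,\La^-)$ of $X_\delta$ such that $\La'^+$ is a modification of $\La^+$ of sign $\pm$. Let $p_0,p_1:\cH^\pm\to X_\delta$ be the two projections. Inside the space of all modifications of $\La^+$, the space $\cH^\pm$ is the zero locus of a tautological section of
\begin{equation}\label{eq:N}
N^+=\Hom\big(Q_\bullet,\ (\pi-\zeta)^{-1}\La^-_\bullet/\La^-_\bullet\big),\qquad\text{resp.}\qquad N^-=\Hom(\La^-_\bullet,\ Q_{\bullet+\ep}).
\end{equation}
These spaces of maps of chains are vector bundles of rank $n$, since a chain is a projective module over a hereditary order. Hence $p_0$ is quasi-smooth of relative virtual dimension $0$. It is also proper. So it has a Gysin map, compatible with base change, and we obtain operators $\mathsf H^\pm=p_{0!}\,p_1^*$ on $H^*(X_\delta/\Gamma)$.

For a sequence of signs $\be=(e_1,\ldots,e_k)$, let $\cH^\be$ be the composed correspondence. Its outer projections are $p_0$ and $p_k$, and its operator is $\mathsf H^\be=\mathsf H^{e_1}\cdots\mathsf H^{e_k}$. Let $\cT$ be the $K$-theory class of the relative tangent complex of $p_0$.

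In \S\ref{s:int} we attach an integer $j$ to $D$. It defines the automorphism
\begin{equation}\label{eq:tau}
\tau(\La^+_\bullet,\La^-_\bullet)=(\La^-_{\bullet+j},\ w^{-1}\La^+_{\bullet+j+\ep})
\end{equation}
of $X_\delta$. For $\delta$ defined over $\F'$, put $\Phi=\tau\circ\Frob_{\F'}$ and
$$I^\be(\delta)=\Tr\big(\mathsf H^\be\circ\Phi^*\mid H^*(X_\delta/\Gamma)\big).$$
Let $\Fix^\be_\delta\subset\cH^\be/\Gamma$ be the locus where $p_0=\Phi\circ p_k$ as maps to $X_\delta/\Gamma$.

\begin{lem}\label{lem:const}
The spaces $X^t_\delta$, $\cH^\be$ and $\Fix^\be_\delta$, the class $\cT$, and the above traces are unchanged if $\delta$ is replaced by a polynomial $\delta'$ over $\F'$ that is congruent to it modulo a large power of $\pi$. This power is independent of $\F'$.
\end{lem}
\begin{proof}
By Hensel's lemma, $\delta'$ has a root $w'\in L$ close to $w$. Then $O[w']=O[w]$ and $w'/w$ is a unit of this ring.
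\end{proof}

\subsection{Two results on traces}
Let $Z$ be a projective $\F$-scheme with Fulton class $c_F(Z)$. For $\cT\in K^0(Z)$, put $\deg(Z,\cT)=\int c(\cT)^{-1}\cap c_F(Z)$. This number is multiplicative in finite \'etale covers. If $Z$ has a perfect obstruction theory of virtual dimension $0$ with virtual tangent class $\cT$, then
\begin{equation}\label{eq:siebert}
\chi(Z,\mathcal O^{\mathrm{vir}})=\deg\,[Z]^{\mathrm{vir}}=\deg(Z,\cT)
\end{equation}
by virtual Riemann--Roch \cite{FG} and Siebert's formula \cite[Theorem 4.6]{Si}.

\begin{prop}\label{prop:trace}
The space $\Fix^\be_\delta$ is a projective scheme, and $I^\be(\delta)=\deg(\Fix^\be_\delta,\cT)$.
\end{prop}

From now on, $\mathsf T$ is one of the two truncated series
\begin{equation}\label{eq:T}
1+2u\,\mathsf H^+\pmod{u^2},\qquad\qquad \exp\big(u(\mathsf H^++\mathsf H^-)\big)\pmod{u^{k_0+1}}.
\end{equation}
All identities in $u$ are meant modulo the same power of $u$. Put $I(\delta,u)=\Tr(\mathsf T\circ\Phi^*\mid H^*(X_\delta/\Gamma))$.

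\begin{thm}\label{thm:lie}
There are polynomials $A_t\in\Q[u]$ such that, for all admissible $\delta\in O_F[T]$,
$$I(\delta,u)=\sum_tA_t(u)\,O_t(\delta,u).$$
If $\ep=1$, only types $(\mu,\emptyset)$ with $\mu$ a partition into at most $d$ parts are needed.
\end{thm}

Both results are proved in Part 2. We assume them for the rest of Part 1.

\section{Intersection Numbers}\label{s:int}

\subsection{Moduli spaces}
By \cite[Theorem 8.3]{HS}, strict $O_F$-modules are anti-equivalent to local shtukas. Since $D$ and $D^{\mathrm{op}}$ have the same index and the same orbital integrals, we simply write $D$ for the algebra that acts on the left of the shtukas.

Let $\fP$ be the radical of $O_C$. We have $O_D=O_C\oplus\Pi O_C$, where $\Pi$ is conjugate linear, normalizes $O_C$, and satisfies $\Pi^2O_C=\fP^\ep$. By \cite[Lemma 3.6]{LM}, this can be checked in one model. Let $D_0$ be the division algebra in the class of $D$. If $\ell$ is even, embed $E$ in $D_0$ and let $\Pi$ be a suitable uniformizer of $D_0$. If $\ell$ is odd, take $O_D=M_m(O_{D_0})\otimes\mathrm{End}_{O_F}(O_E)$ and let $\Pi$ be the Galois conjugation.

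By an \emph{$O_C$-lattice} over an $\F$-algebra $R$ we mean a lattice $M\subset C\widehat\otimes_{\F_q}R$ that is locally free of rank one over $O_C\widehat\otimes R$. We define $O_D$-lattices in the same way. Every $M$ has an eigenspace decomposition $M^+\oplus M^-$ under $O_E$, and it induces the $O_D$-lattice $\wt M=M\oplus\Pi M$. By Morita equivalence, $M^+$ and $\wt M$ are chains of ranks $n$ and $2n$. A modification of $M$ is by definition a modification of $M^+$. It induces one of $\wt M$, with quotient $\wt Q=Q\oplus\Pi Q$.

For $b\in H(\breve F)$, let $\cM^\be_C$ parametrize sequences of $O_C$-lattices $M_0,\ldots,M_k$ such that $M_i$ is a modification of $M_{i-1}$ of sign $e_i$ and such that $M_0=b\sigma(M_k)$. Define $\cM_D^\be\supset\cM^\be_C$ in the same way with $O_D$-lattices. A square-zero deformation does not move $M_0$. Hence these spaces are formally smooth over $\F$, of dimensions $kn$ and $2kn$, and their tangent bundles are successive extensions of the tangent bundles of the spaces of modifications.

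Let $g\in G_b$ be regular semi-simple with invariant $\delta$. Put $\mathcal I(g)=\cM_C^\be\cap g\cM_C^\be$ and
$$\Int^\be(g)=\chi\big(\Gamma^\sigma\backslash\mathcal I(g),\ \mathcal O_{\cM_C^\be}\otimes^{\mathbb L}\mathcal O_{g\cM_C^\be}\big).$$
Let $\Int^\be(\delta)$ be the sum of these numbers over all $\sigma$-conjugacy classes $b$ and all double cosets $H_bgH_b$ of invariant $\delta$. Set $\Int_k=\sum_{\be\in\{\pm\}^k}\Int^\be$. The proof of Proposition \ref{prop:compare} will show that the quotients are proper schemes and that the sums are finite.

For $\be=\emptyset$, only $b=1$ contributes. Thus $\Int^\emptyset(\delta)$ is $\Orb(g,f_D)$ if there is $g\in G$ of invariant $\delta$, and is $0$ otherwise. For $\be=(+)$, we recover the spaces of \cite[Definition 4.12]{LM}, with structure morphism given by the leg. Here we label by $+$ the eigenspace that carries the cokernel of the Frobenius. By \cite[Proposition 4.6]{LM}, at most one double coset contributes. So the right hand side of Conjecture \ref{conj} is $2\Int^{(+)}(\delta_\gamma)\log(q)$.

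\subsection{Comparison with lattice chains}

\begin{prop}\label{prop:compare}
\textup{(1)} If $\delta$ is integral, then $\Int^\be(\delta)=I^\be(\delta)$.

\textup{(2)} If $\ep=1$ and $\delta$ is not integral, then $\Int^\be(\delta)=0$.

\textup{(3)} Let $\ep=0$. Then $\Int^\be(\delta)=0$ unless $\delta=\delta_1\delta_2$, where both degrees $n_1,n_2$ are divisible by $d$, where $\delta_1$ is integral, and where all roots of $\delta_2$ have absolute value $>1$. In that case
$$\Int^\be(\delta)=\Int^\be(\delta_1)\cdot\Int^\emptyset(\delta_2^*).$$
Here the roots of $\delta_2^*$ are the inverses of those of $\delta_2$, and the factors refer to the algebras of degree $2n_i$ in the Brauer class of $D$. In degree $0$, we read $\Int^\emptyset=1$ and $\Int^\be=0$ for $\be\neq\emptyset$.
\end{prop}
\begin{proof}
We may take $g=1+z$ with $z=z_g$. Double cosets then correspond to $H_b$-conjugacy classes of $z$. Let $\iota$ be the $D$-linear $O_E$-action on induced lattices, and write $O_E=O_F[\omega]$. Over $\mathcal I(g)$, all $\wt M_i$ are stable under both $\iota(\omega)$ and its conjugate by $g$. The difference $\Delta$ of these two operators satisfies
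$$\Delta\in \frac{z}{1+z}\,O_E^\times,\qquad\Delta^2\in\frac{z^2}{1-z^2}\,O_F^\times .$$

(1) In this case $1+z$ is a unit of $O_F[z]$. Hence $\mathcal I(g)$ is the locus in $\cM_C^\be$ where $z$ preserves all $\wt M_i$, and $g$ fixes it pointwise.

Choose a primitive idempotent $e_0$ in the $+$ component of $O_C\widehat\otimes\F$, and put
$$\La_i^+=e_0\fP^iM,\qquad\La_i^-=e_0\fP^i\Pi M.$$
We use $z$ to identify both ambient spaces with $L$, in such a way that its two components become $1$ and $w$. Since $\Pi^2O_C=\fP^\ep$, the lattices $M$ with $z\wt M\subseteq\wt M$ are exactly the points of $X_\delta$.

The idempotent $\sigma^{-1}(e_0)$ lies in the $-$ component. The normalizer of a hereditary order with equal blocks acts transitively on its primitive idempotents. So $\sigma^{-1}(e_0)=y^{-1}e_0y$ with $y=y_0\Pi$, where $y_0$ generates $\fP^j\widehat\otimes\F$ for some $j$. This is the integer used in \eqref{eq:tau}. Multiplication by $y$ commutes with $z$ and gives isomorphisms
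$$\sigma^{-1}(e_0)\fP^iM\cong\La^-_{i+j},\qquad \sigma^{-1}(e_0)\fP^i\Pi M\cong\La^+_{i+j+\ep}.$$
Hence, as $b$ runs through the Frobenius structures that commute with $z$, the map $b\sigma$ runs through $L^\times\cdot\Phi$. Over $\breve F$, the element $z$ is determined by $\delta$ up to conjugation. By Lang's theorem for $O_L^\times$, the isomorphism classes of pairs $(b,z)$ therefore correspond to $\Gamma_\sigma$. This gives
$$\coprod_{(b,z)}\Gamma^\sigma\backslash\mathcal I(1+z)\ \cong\ \Fix^\be_\delta.$$

A step of sign $+$, resp.\ $-$, contributes
$$\Hom_{O_C}\big(Q,\ \Pi\cdot(\pi-\zeta)^{-1}M_{i-1}/M_i\big),\qquad\text{resp.}\qquad \Hom_{O_C}\big(M_i/(\pi-\zeta)M_{i-1},\ \Pi Q\big)$$
to the normal bundle of $\cM^\be_C$ in $\cM^\be_D$. As $Q$ lies in the $+$ component, these are the bundles \eqref{eq:N}. Moreover, $g$ identifies the tangent bundles of $\cM^\be_C$ and $g\cM^\be_C$ along $\mathcal I(g)$. So the derived intersection has virtual tangent class $\cT$. Now apply \eqref{eq:siebert} and Proposition \ref{prop:trace}.

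(2) If $\ep=1$, then $\wt M/\Pi\wt M=M/\fP M$, and $\iota$ acts on this quotient through $O_E\subset O_D$. At a point of $\mathcal I(g)$, the same holds for the conjugate action, so $\Delta\wt M\subseteq\Pi\wt M$. Thus $z^2/(1-z^2)$ is topologically nilpotent. Then so is $z^2$, and $\delta$ is integral.

(3) Over $\mathcal I(g)$, the element $(1-z^2)^{-1}$ preserves all lattices and commutes with both $O_E$-actions. Its unit part and its topologically nilpotent part give the factorization $\delta=\delta_1\delta_2$ and split all lattices, $\wt M_i=\wt M_i^{(1)}\oplus\wt M_i^{(2)}$. The two $O_E$-actions agree on each $\wt Q$, so $\Delta\wt Q=0$. But $\Delta$ is invertible on the second summand. Hence this summand is never modified. It is an \'etale local shtuka, and so is locally constant. This forces $d\mid n_2$. It also shows that $\mathcal I(g)$ is the product of $\mathcal I(g_1)$ with the discrete set that defines $\Int^\emptyset(g_2)$.

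Compared with the first factor, the tangent bundle of $\cM^\be_C$ has additional terms: the spaces of $O_C$-linear maps between $Q$ and the constant module $M^{(2)}$. The same terms occur once for $g\cM^\be_C$ and twice for $\cM^\be_D$. They cancel in the virtual tangent class, so $\Int^\be(\delta)=\Int^\be(\delta_1)\Int^\emptyset(\delta_2)$ by \eqref{eq:siebert}. Finally, $\Pi$ is a unit. The substitution $g_2\mapsto g_2\Pi$ thus preserves the orbital integral, and it replaces $\delta_2$ by $\delta_2^*$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}
Let $\Int(\delta,u)$ be $\Int^\emptyset(\delta)+2u\Int^{(+)}(\delta)$ or $\sum_{k\le k_0}\Int_k(\delta)u^k/k!$, according to the choice in \eqref{eq:T}. Put $u=s\log q$. We need a function $f'$ with $\Orb(\gamma,f',s)=\Int(\delta_\gamma,u)$ for all $\gamma$, modulo the given power of $u$.

Left translation by a suitable element of $H'$ multiplies orbital integrals by $q^s=\exp(u)$, and every $A_t$ is congruent to a polynomial in $\exp(u)$. By Theorem \ref{thm:lie}, Lemma \ref{lem:orb} and Proposition \ref{prop:compare}(1), there is a $\Q$-linear combination $f^{(n)}$ of translates of the $\phi_t$ whose orbital integral is $\Int(\delta_\gamma,u)$ for integral $\delta_\gamma$, and is $0$ otherwise. If $\ep=1$, then we are done by Proposition \ref{prop:compare}(2).

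Let $\ep=0$. Put $P=\mathrm{diag}(1_n,0)$ and $S(\gamma)=1-(P-\gamma^{-1}P\gamma)^2$. This element commutes with $P$ and $\gamma^{-1}P\gamma$, and it equals $(1-z^2)^{-1}$ for $\gamma=1+z$. Fix $n=n_1+n_2$ with $d\mid n_i$. Put $f_1=f^{(n_1)}$. On its support, the eigenvalues of $S$ are units.

Let $\phi=\sum A_t(0)\phi_t$ be the function obtained in degree $n_2$. Let $f_2(\gamma)$ be $\phi\big(\gamma\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\big)$ if $S(\gamma)$ is topologically nilpotent, and $0$ otherwise. Interchanging the two block columns preserves $\Omega(-,0)$ and replaces $\delta$ by $\delta^*$. On the support of $f_2$, both off-diagonal blocks have unit determinant, so $\Omega$ does not depend on $s$ there. Hence $\Orb(\gamma_2,f_2,s)=\Int^\emptyset(\delta^*_{\gamma_2})$ whenever $S(\gamma_2)$ is topologically nilpotent.

Let $U\subset G'$ be the open subset where $S$ has $2n_1$ unit and $2n_2$ topologically nilpotent eigenvalues. Let $U_i\subset GL_{2n_i}(F)$ be the subsets where all eigenvalues are of the first, resp.\ second kind. Decomposing $F^{2n}$ under $S(\gamma)$ identifies $U$ with the $(H'\times H')$-space induced from $U_1\times U_2$. The transfer factor is multiplicative on $U_1\times U_2$, and it is invariant under the standard maximal compact subgroup of $H'\times H'$. Push forward the product of $f_1\otimes f_2$ with the indicator function of this subgroup. Up to a constant, the result is a function on $U$ with orbital integrals $\Orb(\gamma_1,f_1,s)\Orb(\gamma_2,f_2,s)$. By Proposition \ref{prop:compare}(3), the sum of these functions over all $(n_1,n_2)$ is the desired $f'$.\qed

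\part{Hitchin fibrations}

\section{Hitchin Spaces}\label{s:hitchin}

\subsection{Newton polygons}
Let $\nu$ be the Newton polygon of an admissible polynomial $\delta=T^n+\delta_1T^{n-1}+\ldots+\delta_n$, that is, the lower convex hull of the points $(i,v(\delta_i))$. Its endpoint is $(n,r(\nu))$. Write its slopes in lowest terms as $\alpha_j/\beta_j$ and the lengths of its edges as $m_j\beta_j$. The polynomials with polygon $\nu$ form an open subset of the linear space defined by $v(\delta_i)\ge\nu(i)$. Over this stratum, Hensel's lemma provides slope factorizations $\delta=\prod\delta^{(j)}$ and $L=\prod L_j$.

In $L_j$, put $\theta_j=w^{\beta_j}\pi^{-\alpha_j}$ and choose a Laurent monomial $\varpi_j$ in $w$ and $\pi$ of valuation $1/\beta_j$. We take $\varpi_j=\pi$ if $\alpha_j=0$ and $\varpi_j=w$ if $\alpha_j=1$. The ring
$$R_j=\F[\![\varpi_j]\!][\theta_j]\subset L_j$$
describes the strict transform of the curve $\delta^{(j)}=0$ in the toric chart with coordinates $(\varpi_j,\theta_j^{\pm1})$. It contains $\pi$ and $w$, and it is free of rank $m_j$ over $\F[\![\varpi_j]\!]$, also in families. We have $R_j/\varpi_j=\F[\theta_j]/(\bar\delta_j)$, where the \emph{residual polynomial} $\bar\delta_j$ is read off from the $j$-th edge.

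We call $\delta$ \emph{generic} if all $\bar\delta_j$ are separable. Then $R_j\cong\F[\![\varpi_j]\!]^{m_j}$. Ordering the roots of the $\bar\delta_j$ defines a geometrically connected Galois cover of the generic locus, with group $W_\nu=\prod S_{m_j}$.

A first order variation $\dot\delta$ of $\delta$ moves the root $w$ by $\dot w=-\dot\delta(w)/\delta'(w)$. For $\xi\in L$, put
$$\langle\xi,\dot\delta\rangle=\Res_{\pi=0}\Tr(\xi\dot w)\,d\pi.$$

\begin{lem}\label{lem:conormal}
If $\pi\xi w\in\prod_j\varpi_jR_j$, then $\langle\xi,\dot\delta\rangle=0$ for all $\dot\delta$ that are tangent to the Newton stratum.
\end{lem}
\begin{proof}
By the slope factorization, we may assume that there is a single slope $\lambda$. Consider the Gauss valuation on $\breve F[T^{\pm1}]$ with $v(T)=\lambda$. The element $\pi\xi w$ is represented by a Laurent polynomial $f$ with $v(f)>0$, and $v(\dot\delta)\ge n\lambda$. By Euler's formula, $-\Tr(\pi\xi\dot w)$ is the coefficient of $T^{n-1}$ in the remainder of $f\dot\delta/T$ modulo $\delta$. Both extreme terms of $\delta$ have the minimal valuation $n\lambda$, so passing to the remainder does not lower the valuation. As $v(f\dot\delta/T)>(n-1)\lambda$, that coefficient lies in $\pi O$.
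\end{proof}

\subsection{Moduli spaces}
We view $\pi$ as the coordinate of $\PP^1$. Fix integers $M\geq0$ and $N\gg0$. Let $\cA$ be the $\F_q$-variety of triples $(a,b,\infty')$ of the following kind:
\begin{itemize}
\item $a=T^n+a_1T^{n-1}+\ldots+a_n$ has coefficients $a_i\in\F[\pi]$ of degree $\le iN$, and the spectral curve $C_a$ in the total space of $\mathcal O(N)$ is integral;
\item $b$ is a monic divisor of $a_n$ of degree $M$ such that $a_n/b$ is prime to $\pi b$;
\item $\infty'\in C_a$ is a point above $\infty$ at which $C_a\to\PP^1$ is \'etale.
\end{itemize}
We denote such a triple by $a$. The variety $\cA$ is \'etale over the space of polynomials, and every $a$ is admissible as an element of $O[T]$. We again write $w$ for the function $T$ on $C_a$.

Let $\cM^t$ parametrize $a\in\cA$ together with two chains $\cE^+_\bullet\subseteq\cE^-_\bullet$ of torsion-free sheaves of rank one on $C_a$. The chains are constant away from $0$ and have steps $\mu$ at $0$. We require that $\cE^+_i=\cE^-_i$ outside the zeros of $b$, and that $w\cE_i^-\subseteq\cE^+_{i'}$ over $\mathbb A^1$. Sheaves are always rigidified at $\infty'$ and taken up to twists by $\infty'$.

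The map $f:\cM^t\to\cA$ is projective, because $\cM^t$ is closed in a product of Quot schemes over the compactified Jacobian \cite{AK}. Put
$$K^t=Rf_*\Ql=\bigoplus_c K^t_c,$$
where $c$ is the length of $\cE_0^-/\cE_0^+$.

The correspondences $\cH^\be$ are defined on $\cM^{t_D}$ as before, now with legs in $\mathbb A^1$. The legs are zeros of $b$, so $p_0$ is still proper. The automorphism $\tau$ is defined by \eqref{eq:tau}, where $w^{-1}$ is applied only along the zeros of $b$. We obtain endomorphisms $\mathsf H^\be$ and $\tau^*$ of $K^{t_D}$.

\subsection{Deformations}
Push forward to $\PP^1$. A point of $\cM^t$ becomes a pair of parabolic bundles with maps $x:\cE^+\to\cE^-$ and $x':\cE^-\to\cE^+(N)$ such that $x'x=w$. The additional data $b$ and $\infty'$ deform uniquely. The \emph{local datum} at a point of $\PP^1$ is the restriction of $(\cE^\pm,x,x')$ to the formal disc. It is a pair of integral matrices up to change of bases, and at $0$ the pair lies in $\fA_\mu\times\fP_t$.

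\begin{lem}\label{lem:jets}
Fix integers $\kappa$ and $e$, and let $N$ be large. For every set $\Sigma\subset\PP^1$ of at most $\kappa+1$ points, the map from $\cM^t$ to the stack of $e$-jets of local data at $\Sigma$ is smooth. In particular, $\cM^t$ is smooth.
\end{lem}
\begin{proof}
Deformations are governed by a complex of vector bundles $\mathfrak g_0\to\mathfrak g_1$. Here $\mathfrak g_0$ consists of the parabolic endomorphisms of $\cE^+$ and $\cE^-$, and $\mathfrak g_1$ consists of the variations of $(x,x')$. The obstructions in question lie in $\mathbb H^2$ of its twist by $-e\Sigma$. By Serre duality, a linear form on this group is a pair $(\xi x',x\xi)$, where $\xi$ is a rational endomorphism-valued differential that commutes with $w$. The two components have poles of order at most $e+1$ along $\Sigma$, and their product $\xi^2w$ is an endomorphism of $\cE_0^+$ with values in a line bundle of degree at most $2(e+1)(\kappa+1)-N<0$. So $\xi^2w$ is nilpotent. Since $C_a$ is integral, $\xi=0$.
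\end{proof}

The Euler characteristic of the deformation complex does not depend on $c$, so $\cM^t$ is equidimensional.

Let $y\in\cM^t(\F)$ lie above $a$. Let $\Xi(y)\subset L$ be the annihilator of all variations $\dot a$ that come from deformations of the local datum at $0$.

\begin{lem}\label{lem:tangent}
\textup{(1)} If $\xi\in\Xi(y)$, then $(\pi\xi)^2w$ is topologically nilpotent.

\textup{(2)} Assume that $C_a$ is smooth over $\PP^1\setminus\{0\}$ and that $b/\pi^r$ is square-free. Then the image of $df_y$ contains every $\dot a\in T_a\cA$ that is annihilated by $\Xi(y)$.
\end{lem}
\begin{proof}
(1) The condition is $\Res\Tr\big(\xi(\dot x'x+x'\dot x)\big)d\pi=0$ for all $\dot x\in\fA_\mu$ and $\dot x'\in\fP_t$. The lattices $\fA_\mu$ and $\pi^{-1}\fP_\mu$ are dual to each other, and $\fP_\mu\subseteq\fP_t$. Hence $\pi\xi x'\in\fP_\mu$ and $\pi x\xi\in\fA_\mu$. Their product $(\pi\xi)^2w$ lies in $\fP_\mu$.

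(2) At a point other than $0$, the same computation shows that $\xi x'$ and $x\xi$ are integral for every $\xi$ in the local annihilator. Either $x$ is invertible there, or $\det w$ has a simple zero. In both cases $\xi$ is integral. As the curve is smooth, $\xi$ is then a polynomial in $w$ with integral coefficients, and it annihilates every $\dot a$ by Euler's formula. So $\dot a$ lifts to the local datum at every point of $\PP^1$.

It also lifts over an open subset where $x$ and the discriminant are invertible. On a punctured disc, any two lifts are isomorphic because $w$ is regular semi-simple. Hence the lifts can be glued.
\end{proof}

\subsection{The product formula}
Let $a\in\cA(\F')$ be such that $b/\pi^r$ is square-free, and let $d_1,d_2,\ldots$ be the degrees of its irreducible factors over $\F'$. Put
$$B(a,u)=\prod_i\big(\exp(d_iu)+(-1)^{d_i}\exp(-d_iu)\big).$$
Let $C_a^\dagger$ be obtained from $C_a$ by normalizing above $0$. Let $\rho(a)>0$ be the number of $\F'$-points of its compactified Jacobian.

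\begin{prop}\label{prop:product}
We have
\begin{align*}
\Tr\big(\mathsf T\circ\Phi^*\mid K^{t_D}_a\big)&=\rho(a)\,B(a,u)\,I(a,u),\\
\sum_c(-1)^c\exp((M-2c)u)\Tr\big(\Frob_{\F'}\mid K^t_{c,a}\big)&=\rho(a)\,B(a,u)\,O_t(a,u).
\end{align*}
\end{prop}
\begin{proof}
This is a variant of Ng\^o's product formula \cite{Ngo}. Choose $e\geq 1$ with $\pi^eO_L\subset O[w]$, and put $U=(O_L/\pi^e)^\times$. Let $\bar P$ parametrize torsion-free sheaves of rank one on $C_a^\dagger$ with a trivialization modulo $\pi^e$. The line bundles form a connected group $P$ that acts on $\bar P$, and $L^\times/(1+\pi^eO_L)=U\times\Gamma$ maps to $P$. Let $\cS$ be the set of subsets of the roots of $b/\pi^r$. We view its elements as divisors on $C_a$ contained in $\{w=0\}$.

Given a point of $\bar P\times X_a^t\times\cS$, use the sheaf as $\cE^+$ away from $0$, twist it by the divisor to obtain $\cE^-$, and glue in the two chains at $0$. This gives a diagram
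\begin{equation}\label{eq:roof}
\cM^t_a\ \longleftarrow\ \cY=(\bar P\times X^t_a\times\cS)/\Gamma\ \longrightarrow\ X^t_a/\Gamma\times\cS.
\end{equation}
The group $U$ acts freely on $\cY$. The map $\cY/U\to\cM_a^t$ is proper and bijective on reduced subspaces, hence a universal homeomorphism. The right hand map is a fibration with fiber $\bar P$.

The correspondences and $\tau$ lift to $\cY$, and both squares formed with $p_0$ are cartesian. They act on $\bar P$ by translations from $P$, as does $\Gamma$. Such translations are trivial on cohomology. So the two Leray spectral sequences show that a trace on $\cM^t_a$ is $\#\bar P(\F')/\#U(\F')=\rho(a)$ times the corresponding trace on $H^*(X^t_a/\Gamma)\otimes H^0(\cS)$.

On this tensor product, $\mathsf H^\pm$ is the sum of the local operator and of an operator on $H^0(\cS)=\bigotimes\Ql^2$. The latter is the sum over all roots of an elementary matrix $n^\pm$, where $n^++n^-=J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The map $\tau$ takes complements, so it acts by $J$ on each factor. Thus $\mathsf T\circ\Phi^*$ is a tensor product. A Frobenius cycle of $d_i$ roots contributes the trace of
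$$\big((1+2un^+)J\big)^{d_i},\qquad\text{resp.}\qquad\big(\exp(uJ)J\big)^{d_i}.$$
In both cases this is $\exp(d_iu)+(-1)^{d_i}\exp(-d_iu)$, modulo the relevant power of $u$. In the second identity, the sum over the Frobenius-stable subsets gives the same factor.
\end{proof}

The argument also shows that the local traces do not depend on the choice of $\Gamma$.

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Take $M=r$ and $N$ large. By the Chinese remainder theorem, there is a polynomial $a$ over $\F'$ that is close to $\delta$ at $0$, Eisenstein at $1$, and has a simple rational root at $\infty$. It defines a point of $\cA(\F')$ with $b=\pi^r$, so $\cS$ is a single point. By Lemma \ref{lem:const}, we may assume $\delta=a$.

Let $\Fix_a$ be the part above $a$ of the fixed locus on $\cM^{t_D}$. It is open and closed in that fixed locus, and projective. Since $\cM^{t_D}$ is smooth and $f$ is proper, the Lefschetz formula \cite[Proposition A.12]{YZ} applies. It states that $\Tr(\mathsf H^\be\circ\Phi^*\mid K^{t_D}_a)$ is the degree, on $\Fix_a$, of the intersection of $[\cH^\be]^{\mathrm{vir}}$ with the graph of $\Phi$. The virtual tangent class of this intersection is $\cT$. Together with the previous proof, we get
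$$\rho(a)\,I^\be(\delta)=\deg(\Fix_a,\cT).$$

Now take fixed loci in \eqref{eq:roof}. Both resulting maps are formally \'etale. Indeed, the Frobenius of a square-zero thickening $R\to R/\mathfrak a$ factors through $R/\mathfrak a$. So the point $p_0=\Phi p_k$ has a unique lift, and the squares formed with $p_0$ are cartesian. By Lang's theorem, the two maps are, up to universal homeomorphism, coverings of degrees $\#U(\F')$ and $\#\bar P(\F')$. Hence they are finite \'etale of these degrees. They are compatible with $\cT$. It follows that $\Fix^\be_\delta$ is projective and that $\deg(\Fix_a,\cT)=\rho(a)\deg(\Fix^\be_\delta,\cT)$.
\end{proof}

\section{Newton Strata}\label{s:newton}

From now on we fix a bound $\kappa$, large in terms of $n$ and $M$. We replace $\cA$ by the open subset where the arithmetic and the geometric genus of $C_a$ differ by at most $\kappa$. The integer $N$ is taken large in terms of $n$, $M$ and $\kappa$. In this section and the next, we work over $\F$.

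Let $\cA_\nu\subset\cA$ be the locus where $a$ has Newton polygon $\nu$ at $0$. Only the finitely many $\nu$ with $r(\nu)\le M$ occur. Each $\cA_\nu$ is open in an affine space: use the coefficients of $b$ and $a_n/b$ as coordinates, and replace the leading coefficient of $a_n$ by the marked root at $\infty$. The rings $R_j$ define a flat family of integral, locally planar curves $C'_a\to C_a$ over $\cA_\nu$.

\begin{thm}\label{thm:newton}
Every simple perverse constituent of $K^t|_{\cA_\nu}$ has support $\cA_\nu$.
\end{thm}

The complexes with this property form a thick subcategory, meaning a triangulated subcategory that is closed under direct summands. We first show that a single complex generates a thick subcategory containing all $K^t|_{\cA_\nu}$, and then study that complex.

\subsection{Deligne--Lusztig reduction}
Let $f_\nu:Y_\nu\to\cA_\nu$ parametrize the following data:
\begin{itemize}
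\item a torsion-free sheaf $\cE^+$ of rank one on $C'_a$, with completion $\bigoplus_j\La_j$ at $0$;
\item a $\theta_j$-stable full flag in each $\La_j/\varpi_j\La_j$;
\item a sheaf $\cE^-\supseteq\cE^+$ as before, but now equal to $\cE^+$ at $0$.
\end{itemize}
The morphism $f_\nu$ is projective. The datum at $0$ is the same as a tuple of full chains $\La_{j,\bullet}$ with
\begin{equation}\label{eq:shift}
w\La_{j,i}=\La_{j,i+\alpha_jm_j}.
\end{equation}
In other words, it is a tuple of elements $w_j\in\omega_jI_j$ up to $I_j$-conjugation, where $I_j$ is an Iwahori subgroup of $GL_{m_j\beta_j}$ and $\omega_j$ is a fixed element of its normalizer.

\begin{prop}\label{prop:DL}
The complex $K^t|_{\cA_\nu}$ lies in the thick subcategory generated by $Rf_{\nu*}\Ql$.
\end{prop}
\begin{proof}
Let $\cW\to\cA_\nu$ parametrize the data $\cE^+\subseteq\cE^-$ over $\PP^1\setminus\{0\}$ together with an arbitrary full chain $\La$ at $0$. The relative position of $\La$ and $w\La$ takes values in the extended affine Weyl group, and it defines strata $\cW_x$ of finite type. For an Iwahori-equivariant complex $A$ on the affine flag variety, let $K(A)$ be the direct image with compact supports of $A(\La,w\La)$ along $\cW\to\cA_\nu$. Let $\Delta_x$ be the constant sheaf on the cell of $x$, extended by zero.

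Refine $\La^+$ to a full chain and forget $\La^-$. The first step is a flag bundle. The fiber of the second step depends only on the pair $(\La,w\La)$. Hence $K^t|_{\cA_\nu}$ is a direct summand of some $K(A)$, and it suffices to treat the $K(\Delta_x)$.

\emph{Step 1.} We have $K(A*A')\cong K(A'*A)$, because both are the direct image of $A(\La,\La')\otimes A'(\La',w\La)$ from the space of pairs of chains. Let $s$ be a simple reflection such that $sxs\neq x$ is not longer than $x$. Then $sx<x$ or $xs<x$, say the former. We get $K(\Delta_x)\cong K(\Delta_{sx}*\Delta_s)$. The complex $\Delta_{sx}*\Delta_s$ equals $\Delta_{sxs}$ if $x$ and $sxs$ have the same length. Otherwise, it is supported on elements that are shorter than $x$.

Recall that $x$ is \emph{straight} if the length of $x^e$ is $e$ times that of $x$ for all $e\geq1$. By He--Nie \cite{HN}, see \cite[Theorem 2.3]{He}, every element can be brought by such steps to the form $yx$. Here $x$ is straight, $x$ normalizes a set $J$ of simple reflections that generates a finite group $W_J$, $x$ is minimal in $W_Jx$, and $y\in W_J$. By induction on the length, it suffices to treat $K(\Delta_{yx})$.

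\emph{Step 2.} Let $L_J$ be the reductive quotient of the parahoric subgroup of type $J$. The space of partial chains of type $J$ with relative position $W_Jx$ maps to the conjugation quotient $[L_Jx/L_J]$. The element $x$ permutes the general linear factors of $L_J$, so this quotient is a product of stacks $[GL_e/GL_e]$, one for each cycle. Pushing forward from $\cW_{yx}$ to the partial chains gives the pull back of a complex on this product. By definition, the perverse constituents of that complex are unipotent character sheaves. For $y=1$, it is the Grothendieck--Springer sheaf. Every unipotent character sheaf of $GL_e$ is a direct summand of the latter \cite[\S18]{Lu}. So it suffices to treat $K(\Delta_x)$ for straight $x$.

\emph{Step 3.} Let $x$ be straight and let $x^e$ be a translation. On $\cW_x$, the chains $\La$ and $w^{ei}\La$ have relative position $x^{ei}$ for all $i\geq 1$. Thus $\cW_x$ is empty unless $x$ has Newton point $\nu$. In that case, the elementary divisors of $w^e$ on each lattice of the chain are given by the slopes of $w^e$. After dividing $w^e$ by its smallest elementary divisor, the unit part splits off from the lattice. By induction, the whole chain splits according to the slopes.

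View $x$ as a periodic permutation of the indices of the chain. Being straight, it preserves the order among indices of the same slope. Hence the summands of the chain satisfy \eqref{eq:shift}. Conversely, merging chains that satisfy \eqref{eq:shift} in the pattern prescribed by $x$ gives a point of $\cW_x$. The resulting map $Y_\nu\to\cW_x$ is proper and bijective on geometric points, so $K(\Delta_x)\cong Rf_{\nu*}\Ql$.
\end{proof}

The same reduction has a local consequence. Let $\mathsf K$ be the ring of functions $\F'\mapsto\sum c_i\lambda_i^{[\F':\F_q]}$ with $c_i\in\Ql$ and $\lambda_i\in\Ql^\times$. Let $R(W_\nu)$ be the character ring of $W_\nu$. An element of $\mathsf K\otimes R(W_\nu)$ can be evaluated at every generic polynomial over $\F'$ with polygon $\nu$, by means of its Frobenius class in $W_\nu$.

\begin{lem}\label{lem:generic}
On generic admissible polynomials with polygon $\nu$, each of the functions $I^\be$ and $\#(X^t_{\delta,c}/\Gamma)(\F')$ is given by an element of $\mathsf K\otimes R(W_\nu)$.
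\end{lem}
\begin{proof}
Consider the variety of such polynomials of degree at most $e$ in $\pi$, with $e$ large. Over it, the components of the $\varpi_j$ generate a locally constant group $\Gamma$, and the spaces $X_\delta^t/\Gamma$ form a family. Repeat the previous proof with $\cW$ replaced by the space of full chains in $L$ modulo $\Gamma$. The role of $Y_\nu$ is then played by the $W_\nu$-cover, because the $\prod R_j$-lattices form a $\Gamma$-torsor.

So the cohomology sheaves of the family are lisse, and their geometric constituents are representations of $W_\nu$. The same holds for the generalized eigenspaces of $\mathsf H^\be\circ\tau^*$. This gives the claim for the polynomials of our family. By Chebotarev's theorem, the resulting element does not depend on $e$. Lemma \ref{lem:const} finishes the proof.
\end{proof}

\subsection{A support inequality}
For a projective morphism $f$ with smooth source, $Rf_*\Ql$ is a direct sum of shifted simple perverse sheaves \cite{BBD}. Their supports are called the supports of $f$. The next lemma is the form of Ng\^o's inequality \cite[\S7]{Ngo} that we need. We include a proof because we make no assumption on the fiber dimensions.

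\begin{lem}\label{lem:amplitude}
Let $f:Y\to S$ be a projective morphism of $\F$-varieties with $Y$ smooth and connected. Let $P/S$ be a smooth commutative group scheme with connected fibers that acts on $Y$ with affine stabilizers. Let $Z$ be a support of $f$, let $z\in Z(\F)$ be general, and let $g$ be the dimension of the abelian quotient of $P_z$. Then some summand with support $Z$ has a non-zero stalk at $z$ in a degree $\geq\dim Y-\dim Z+g$.
\end{lem}
\begin{proof}
Put $K=Rf_*\Ql$ and let $i:Z\to S$ be the inclusion. Let $V\subseteq H^*(Y_z)$ be the image of $(i^!K)_z\to K_z$ on cohomology. A simple summand with larger support does not contribute to $V$, since its stalk and its costalk at $z$ lie in different degrees. So $V$ is the stalk of the sum of the summands with support $Z$. By Verdier duality, its degrees are symmetric about $\dim Y-\dim Z$.

By its definition, $V$ is preserved by all morphisms $K\to K[e]$ over the strict henselization of $S$ at $z$. By proper base change, these include the cup products with $H^*(Y_z)$. They also include the contractions with $H_1(P_z)$. Indeed, the relative homology complex of $P/S$ acts on $K$, and its sections over the strict henselization are $H_*(P_z)$.

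Since $\F$ is the algebraic closure of a finite field, $P_z$ contains an abelian subvariety $A$ of dimension $g$. It acts on $Y_z$ with finite stabilizers. Pulling back an ample line bundle along the orbits defines a morphism $Y_z\to\Pic_A$. On each connected component, it is equivariant through an isogeny. Hence a basis $v_1,\ldots,v_{2g}$ of $H_1(A)$ has a dual family $\psi_1,\ldots,\psi_{2g}\in H^1(Y_z)$.

The contractions $\iota_{v_i}$ are derivations. Let $0\neq x\in V$ have maximal degree. Then $\psi_ix=0$ for all $i$, and therefore
$$\psi_1\cdots\psi_{2g}\,\iota_{v_1}\cdots\iota_{v_{2g}}x=\pm x.$$
So $V$ is also non-zero in degree $\deg x-2g$. The claim follows from the symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{thm:newton}}
By Proposition \ref{prop:DL}, it suffices to show that $Y_\nu$ is smooth and that $f_\nu$ has no support other than $\cA_\nu$.

Lemma \ref{lem:jets} also holds for $Y_\nu$, with local datum $(w_j)_j$ at $0$. To see this, note that the deformation complex at $0$ is $\bigoplus_j[\Lie I_j\to w_j\Lie I_j]$. On the blocks $\Hom(\La_i,\La_j)[1/\pi]$ with $i\ne j$, the operator $\mathrm{ad}(w)$ is invertible, with denominators bounded in terms of $\nu$. Add the acyclic complex $\mathfrak n\to[w,\mathfrak n]$ for $\mathfrak n=\bigoplus_{i\neq j}\Hom(\La_i,\La_j)$. We again obtain a complex of vector bundles on $\PP^1$, and the proof of Lemma \ref{lem:jets} applies with a bounded change of the pole orders.

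Let $Y$ be a connected component of $Y_\nu$, let $Z$ be one of its supports, and let $z\in Z(\F)$ be general. Let $\wt C$ be the normalization of $C_z$ and let $g$ be its genus. The group scheme $\Pic^0(C_a)$ acts on $Y$. Its stabilizers are affine, because they map trivially to the Jacobian of the normalization. Write $\dim Y_z=g+h$. Lemma \ref{lem:amplitude} gives
\begin{equation}\label{eq:ineq1}
\dim Y-\dim Z+g\ \le\ 2\dim Y_z=2g+2h.
\end{equation}

\emph{The opposite inequality.} Let $x_1,\ldots,x_e\in\PP^1\setminus\{0\}$ be the points above which $C_z$ is singular, so $e\le\kappa$. Call two points above $z$ \emph{neighbors} if one arises from the other by changing the lattices at $0,x_1,\ldots,x_e$, while keeping their volumes and the line bundle $\mathcal O_{\wt C}\cdot\cE^+$. Only finitely many classes of neighbors have a given line bundle, and $\Pic^0(C_z)$ acts transitively on the line bundles. So the pairs of neighbors with first member in $Y_z$ have dimension at least $g+2h$. The relative positions of their lattices are bounded in terms of $\kappa$ and $M$.

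Fix such relative positions. Let $\mathcal N$ parametrize a point of $Y$, distinct points $x_1,\ldots,x_e\neq0$ above which its spectral curve is singular, and a change of lattices of the given relative positions that stays in $Y_\nu$. For a suitable choice of positions, some component of $\mathcal N|_Z$ dominates $Z$ and has dimension at least $\dim Z+g+2h$. By Lemma \ref{lem:jets}, we may compute $\dim\mathcal N-\dim Y$ on local data, one point at a time.

At $0$, let $y_j$ be the relative position of the $j$-th chains. There is an affine space of new chains, of dimension equal to the length of $y_j$. For each of them, the set of allowed $w_j$ is empty or a coset of $I_j\cap y_jI_jy_j^{-1}$. Its codimension is again the length of $y_j$, so the contribution is $0$. This coset surjects onto the diagonal entries of $\omega_jI_j$, which determine the residual polynomial. Hence the contribution is negative on the locus of non-generic polynomials.

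At $x_i$, let $\lambda^\pm\in\Z^n$ be the relative positions for $\cE^\pm$, and put $N_k^\pm=\#\{p\mid\lambda_p^\pm\ge k\}$. The dimension of the two Schubert cells, minus the number of conditions imposed on $(x,x')$, is
$$\sum_{p<p'}|\lambda^+_p-\lambda^+_{p'}|+\sum_{p<p'}|\lambda^-_p-\lambda^-_{p'}|-\sum_{p,p'}|\lambda_p^+-\lambda_{p'}^-|\ =\ -\sum_{k\in\Z}(N_k^+-N_k^-)^2.$$
Since volumes are preserved, $\sum_k(N_k^+-N_k^-)=0$. So this number is at most $-2$ unless $\lambda^+=\lambda^-$ up to order. In the latter case, $x$ and $x'$ range independently over a lattice that contains the diagonal matrices and is block triangular modulo the uniformizer. A singular point of the curve forces a repeated eigenvalue of $w$ at $x_i$, which is a condition of codimension $1$. If moreover $\det w$ vanishes at $x_i$, then the codimension is at least $2$. Indeed, every component of $\{\det x\cdot\det x'=0\}$ contains diagonal pairs whose product has distinct eigenvalues. We finally add $1$ for the choice of $x_i$. The total contribution of $x_i$ is then $\le0$, and it is negative where $\det w$ vanishes at $x_i$.

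We conclude that $\dim Z+g+2h\le\dim Y$. So equality holds here and in \eqref{eq:ineq1}. This has three consequences: the polynomial $z$ is generic, $w$ is invertible above all $x_i$, and a summand with support $Z$ contributes to the top cohomology of $Y_z$.

\emph{The top cohomology.} By the first two consequences, the flags at $0$ are given by orderings of the residual roots, and $\cE^-$ is given by a subdivisor of a fixed divisor in the smooth locus of $C'_z$. So $Y_z$ is homeomorphic to a finite disjoint union of copies of the compactified Jacobian of $C_z'$. These are irreducible, of dimension the arithmetic genus $g'$ of $C'_z$ \cite{AIK}.

Orderings, subdivisors and line bundles all lift along a trait from the generic point of $\cA_\nu$ to $z$, after a finite extension. Thus every connected component of $Y_z$ is the limit of a part of the generic fiber of dimension $g'$. Its top cohomology is spanned by the $g'$-th power of an ample class, and this power is non-zero on that part. Hence $H^{2g'}(Y_z)$ injects into the cohomology of the generic fiber. A summand with support $Z\neq\cA_\nu$ would lie in the kernel. Therefore $Z=\cA_\nu$.\qed

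\section{The Support Theorem}\label{s:support}

We call $\nu$ \emph{special} if $\alpha_j\le1$ for all $j$. For given $n$, there are only finitely many special polygons. For special $\nu$, let $\cA_\nu^\diamond\subseteq\cA_\nu$ be the open subset defined by the following conditions:
\begin{itemize}
\item $C'_a$ is smooth and $b/\pi^r$ is square-free;
\item the residual polynomial of slope $0$ is separable;
\item the other residual polynomials have no root of multiplicity greater than $2$.
\end{itemize}
Let $\cA_\nu^\circ\subseteq\cA^\diamond_\nu$ be the locus of generic polynomials.

By Bertini's theorem, the general $a$ with a given jet at $0$ has a spectral curve that is smooth away from $0$. Moreover, $C'_a$ is smooth at a double residual root as soon as the term of order one in $\varpi_j$ does not vanish there. Hence $\cA_\nu^\circ$ is dense in $\cA_\nu$. For each positive slope with $m_j\ge2$, the subset $\cA_\nu^\diamond$ also contains the general point of the divisor where two residual roots collide.

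\begin{thm}\label{thm:support}
Every simple perverse constituent of $K^t$ has support $\overline{\cA_\nu}$ for a special polygon $\nu$. Its restriction to $\cA_\nu^\diamond$ is lisse.
\end{thm}
\begin{proof}
The constituent is a direct summand of $K^t$ up to shift. Let $\cA_\nu$ be the stratum that contains the generic point of its support. By Theorem \ref{thm:newton}, the support is $\overline{\cA_\nu}$.

We use the following properties of singular supports \cite{Be,Ba}. Every covector in the singular support of a summand of $Rf_*\Ql$ annihilates the image of $df_y$ for some $y$. If a complex is supported on a smooth subvariety, then it is lisse there if and only if its singular support is contained in the conormal bundle. If it is lisse and non-zero, then its singular support is the whole conormal bundle.

Assume that $\alpha_j\ge2$ for some $j$, and let $a\in\cA_\nu$ be general. Let $\xi$ be $\varpi_j/(\pi w)$ on $L_j$ and $0$ on the other factors. By Lemma \ref{lem:conormal}, the covector $\langle\xi,-\rangle$ is conormal to $\cA_\nu$, and it only depends on $\dot a$ modulo $\pi^{M+1}$. On $L_j$, the element $(\pi\xi)^2w$ has valuation $(2-\alpha_j)/\beta_j\le0$. So $\xi\notin\Xi(y)$ for all $y$ above $a$, by Lemma \ref{lem:tangent}(1). By Lemma \ref{lem:jets}, every jet of a local deformation at $0$ comes from a tangent vector at $y$. Hence $\langle\xi,-\rangle$ does not annihilate the image of any $df_y$. This is a contradiction, so $\nu$ is special.

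Now let $a\in\cA_\nu^\diamond$, let $y$ lie above $a$, and let $\xi\in\Xi(y)$. Then $O_L=\prod R_j$. On a branch of positive slope, $w=\varpi_j$ has normalized valuation $1$ or $2$. Lemma \ref{lem:tangent}(1) then shows that $\pi\xi$ is integral there. A branch of slope $0$ is unramified, and the same lemma shows that $\pi\xi$ is divisible by $\pi$ there. So $\pi\xi w\in\prod\varpi_jR_j$. By Lemmas \ref{lem:conormal} and \ref{lem:tangent}(2), the image of $df_y$ contains $T_a\cA_\nu$. Along $\cA_\nu^\diamond$, the singular support is therefore contained in the conormal bundle.
\end{proof}

\section{Proof of Theorem \ref{thm:lie}}\label{s:end}

\subsection{Test functions for special polygons}
A special polygon $\nu$ is given by the length $n_0$ of its edge of slope $0$ and by a partition $\lambda$ of $n-n_0$. Each part $\lambda_i$ stands for a segment of length $\lambda_i$ and slope $1/\lambda_i$. We have $W_\nu=S_{n_0}\times W_\nu^+$, where $W_\nu^+$ belongs to the positive slopes.

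Let $\mu_0\geq\ldots\geq\mu_{h-1}$ be the transpose of $\lambda$. For a partition $\chi$ of $n_0$, let $t(\nu,\chi)$ be the type with steps $(\mu_0,\ldots,\mu_{h-1},\chi)$, where $B$ is the set of indices of $\chi$.

\begin{lem}\label{lem:triangular}
Let $t=t(\nu,\chi)$.

\textup{(1)} $X^t_\delta$ is empty unless the polygon of $\delta$ lies on or above $\nu$.

\textup{(2)} On generic polynomials with polygon $\nu$, the function $O_t$ is $\exp(r(\nu)u)$ times the permutation character of $S_{n_0}$ on the cosets of the Young subgroup $S_\chi$.
\end{lem}
\begin{proof}
(1) In a basis adapted to $\La^+$, we have $w\in\fP_t$. Consider a principal minor of a matrix in $\fP_t$ whose index set meets some block $i\notin B$ in $e$ elements. Its valuation is at least $e$, since the submatrix maps the $i$-th lattice into a sublattice of colength $e$. A principal $k$-minor has at least $k-n_0$ indices outside $B$. So $v(\delta_k)$ is at least the smallest $e$ with
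$$k-n_0\ \le\ \sum_i\min(\mu_i,e)=\lambda_1+\ldots+\lambda_e.$$
This means $v(\delta_k)\ge\nu(k)$.

(2) Here $r=\mu_0$. By the same estimate, $w:\La^-_0\to\La^+_0$ has colength at least $\mu_0$. So $c=0$ and $\La^+=\La^-$. The part of slope $0$ splits off from the chain. It contributes nothing to the steps outside $B$, hence it fills the steps in $B$. Modulo $\Gamma$, it is given by a distribution of the $n_0$ residual roots among these steps.

The remaining chain has steps $\mu_0,\ldots,\mu_{h-1}$ and satisfies $w\La_i\subseteq\La_{i+1}$. We claim that it exists and is unique modulo $\Gamma$. The element $w^h/\pi$ preserves the chain, so its unit part, which is the part of slope $1/h$, splits off. On that part we have $\La_{i+1}=w\La_i$, all steps equal $\mu_{h-1}$, and $\La_0$ is an arbitrary lattice over the maximal order. What remains is a chain of the same kind with the $h-1$ steps $\mu_i-\mu_{h-1}$. The claim follows by induction on $h$.
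\end{proof}

\subsection{The remainder}
Given elements $A_t\in\mathsf K[u]$, consider the function
$$R=I-\sum_tA_tO_t$$
on admissible polynomials over all $\F'$. By Lemma \ref{lem:generic}, its restriction to the generic polynomials with polygon $\nu$ is an element $R_\nu\in\mathsf K[u]\otimes R(W_\nu)$.

Let $K_0(\cA)$ be the Grothendieck group of Weil complexes on $\cA$, tensored with $\Ql$. It is a $\mathsf K$-module, and the simple perverse Weil sheaves form a $\Ql$-basis. Its elements are determined by their trace functions on all $\cA(\F')$ \cite[Th\'eor\`eme 1.1.2]{La}. For an endomorphism $T$ of a Weil complex $K$, let $[K,T]\in K_0(\cA)$ be the alternating sum of the generalized eigenspaces of $T$ on the perverse cohomology sheaves, weighted by the eigenvalues. Its trace function is $\Tr(T\circ\Frob)$. Put
$$\Theta=[K^{t_D},\mathsf T\circ\tau^*]-\sum_tA_t\sum_c(-1)^c\exp((M-2c)u)\,[K^t_c]\ \in\ K_0(\cA)[u],$$
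where the first term is formed coefficient by coefficient. By Proposition \ref{prop:product}, if $b/\pi^r$ is square-free, then the trace of $\Theta$ at $a$ is
\begin{equation}\label{eq:theta}
\rho(a)\,B(a,u)\,R(a,u).
\end{equation}

By Theorem \ref{thm:support}, every simple sheaf that occurs in $\Theta$ has support $\overline{\cA_\nu}$ with $\nu$ special. If this support is maximal among those that occur, then $\Theta$ is non-zero on $\cA_\nu^\circ$. By \eqref{eq:theta}, we obtain:
\begin{equation}\label{eq:max}
\text{if $\overline{\cA_\nu}$ is a maximal support of $\Theta$, then $R_\nu\ne0$.}
\end{equation}

\begin{lem}\label{lem:monodromy}
Let $\nu$ be special. Assume that $R_{\nu'}=0$ for all special $\nu'\ne\nu$ that lie on or below $\nu$. Then $R_\nu\in\mathsf K[u]\otimes R(S_{n_0})$.
\end{lem}
\begin{proof}
Take $M=r(\nu)$, so that $B(a,u)=1$ on $\cA_\nu$. By \eqref{eq:max}, no support of $\Theta$ strictly contains $\overline{\cA_\nu}$. By Theorem \ref{thm:support}, the restriction of $\Theta$ to a dense open subset of $\cA_\nu$ is then a linear combination of local systems that extend to $\cA_\nu^\diamond$. By \eqref{eq:theta}, it equals $R_\nu\cdot[\mathcal J]$, where $[\mathcal J]$ is the class of the cohomology of the Jacobians of the curves $C'_a$. This class also extends to $\cA_\nu^\diamond$.

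Let $\mathcal G$ be the kernel of $\pi_1(\cA_\nu^\circ)\to\pi_1(\cA_\nu^\diamond)$. Its image in $W_\nu$ is a normal subgroup of $W_\nu^+$. The image contains a transposition in each non-trivial factor, namely the inertia along the corresponding collision divisor. So it is all of $W_\nu^+$.

Write $R_\nu=R'+R''$, where $R'$ collects the irreducible characters that are trivial on $W_\nu^+$. The group $\mathcal G$ acts trivially on all constituents of $R'\cdot[\mathcal J]$, and it has no invariants on any constituent of $R''\cdot[\mathcal J]$. Hence $R''\cdot[\mathcal J]=0$. The trace function of $[\mathcal J]$ is $\rho$, which vanishes nowhere. So $R''=0$.
\end{proof}

\subsection{End of the proof}
Order the special polygons linearly, in such a way that lower polygons come first. Start with $A_t=0$ for all $t$, and assume that we have achieved $R_{\nu'}=0$ for all $\nu'$ that precede $\nu$. Lemma \ref{lem:monodromy} applies to $\nu$. The permutation characters for Young subgroups span $R(S_{n_0})$, and $\exp(r(\nu)u)$ is a unit. So by Lemma \ref{lem:triangular}(2), we can choose the coefficients $A_{t(\nu,\chi)}$ such that $R_\nu=0$. By Lemma \ref{lem:triangular}(1), this does not affect the preceding $R_{\nu'}$. After finitely many steps, $R_\nu=0$ for all special $\nu$.

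If $\ep=1$, then $w^d\La_0^+\subseteq\pi\La_0^+$ on $X_\delta$. Thus $I$ vanishes unless all slopes are at least $1/d$. This property passes to higher polygons, so only polygons with $n_0=0$ and $\lambda_1\le d$ enter the construction. Their types are the ones named in the theorem.

By \eqref{eq:max}, we now have $\Theta=0$ for every choice of $M$, $\kappa$ and $N$ as in \S\ref{s:newton}. Let $\delta\in O_F[T]$ be admissible. Take $M=r$, take $\kappa$ larger than the length of $O_L/O[w]$, and fix a jet of $\delta$ as in Lemma \ref{lem:const}. By Bertini's theorem, if $N$ is large, then the points of $\cA$ with this jet form a non-empty open subset of an affine space over $\F_q$. For all sufficiently large $\F'$, it has an $\F'$-point $a$. At this point $B(a,u)=1$, so \eqref{eq:theta} shows that $R(\delta,u)$ vanishes over $\F'$.

For fixed $\delta$, the coefficients of $R(\delta,u)$ are elements of $\mathsf K$ as functions of $\F'$. An element of $\mathsf K$ that vanishes for all large $\F'$ is zero. Hence $R(\delta,u)=0$ over $\F_q$ as well. This is the desired identity, with coefficients $A_t(\F_q)\in\Ql[u]$. The functions $O_t$ have rational coefficients, and so does $I$ by Proposition \ref{prop:trace}. Applying a $\Q$-linear projection $\Ql\to\Q$ gives coefficients in $\Q[u]$. This proves Theorem \ref{thm:lie}, and with it Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.\qed

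\end{document}
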